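\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
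\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ve}{\varepsilon}
\newcommand{\NE}{\overline{\operatorname{NE}}}
\newcommand{\NM}{\overline{\operatorname{NM}}}
\newcommand{\Eff}{\overline{\operatorname{Eff}}}
\DeclareMathOperator{\WDiv}{WDiv}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}


\begin{document}
\title[Adjoint polytopes and nef curves in characteristic $p$]{Polytopes of adjoint divisors and nef curves in every dimension in characteristic $p>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nef curves, pseudo-effective divisors, positive characteristic, Batyrev's conjecture}
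\subjclass[2020]{14E30, 14G17, 14C20}

\begin{abstract}
We study projective KLT pairs that admit a log resolution, in any dimension and any positive characteristic. We show that the pseudo-effective divisors of the form $K_X+A+B$, with $A$ a fixed ample divisor, make up a rational polytope. We then prove the numerical form of Batyrev's conjecture: coextremal rays are rational and accumulate only on $(K_X+\Delta)^\perp$. Both results hold unconditionally for smooth varieties and for KLT $3$-folds. The proofs use neither the minimal model program nor boundedness of Fano varieties. For $3$-folds in characteristic $p>3$ we deduce the full conjecture. Finally we show that the conjecture is false for PLT pairs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The log minimal model program for $3$-folds is available in characteristic $p>3$ \cite{HX15,Bir16,BW17,HW}. For $p>5$, Das deduced from it that the pseudo-effective divisors $K_X+A+B$ on a $3$-fold form a rational polytope and have finitely many log minimal models \cite[Theorem 1.2]{Das}. In higher dimensions much less is known; see \cite{Wal26} for recent progress on the cone theorem for $4$-folds. Here we prove the polytope theorem in every dimension and every characteristic $p>0$.

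The second half of \cite{Das} concerns the following conjecture, which we state in the form given in \cite{Leh12}.

\begin{conjecture}[{\cite[Conjecture 4.4]{Bat92}}]\label{con:batyrev}
For a projective KLT pair $(X,\Delta)$ one has
\[\NE(X)_{K_X+\Delta\geq0}+\NM(X)=\NE(X)_{K_X+\Delta\geq0}+\sum\R_{\geq0}[C_i],\]
where $\{C_i\}$ is a countable set of $(K_X+\Delta)$-negative movable curves whose rays have no accumulation outside $(K_X+\Delta)^\perp$.
\end{conjecture}

Over $\mathbb C$, the case of terminal $3$-folds is due to Batyrev and Araujo \cite{Bat92,Ara10}. Lehmann \cite{Leh12} proved a version for DLT pairs, with a closure on the right hand side and weaker control of accumulation. The complex KLT case \cite[Theorem 1.9]{Das} combines Araujo's method with Birkar's boundedness of Fano varieties \cite{Bir21}, and Wu \cite{Wu26} has removed the closure for complex DLT pairs. In positive characteristic, Lehmann's version was proved for $3$-folds with $p>5$ in \cite[Theorem 1.8]{Das}. Boundedness of Fano $3$-folds was recently obtained for sufficiently large $p$ by Liu and by Jiang; see \cite{Jia26}. We know of no general result on the conjecture in positive characteristic in dimension at least $4$, or for $3$-folds with $p=2,3$.

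Our first theorem extends the statement on $\mathcal E_{A,\pi}(V)$ in \cite[Theorem 1.2(4)]{Das} and \cite[Corollary 1.1.5]{BCHM10}. One finite set of inequalities works even after an arbitrary nef divisor is added.

\begin{theorem}\label{thm:polytope}
Let $\pi:X\to U$ be a morphism of normal projective varieties of any dimension in characteristic $p>0$, and $A$ a $\Q$-divisor ample over $U$. Let $V\subseteq\WDiv_\R(X)$ be a finite dimensional rational affine subspace containing a divisor $\Delta_0\geq0$ with $(X,\Delta_0)$ KLT. Assume that $X$, together with the prime divisors occurring in $V$, has a log resolution. Put
\[\cL(V)=\{B\in V: B\geq0\text{ and }(X,B)\text{ is LC}\}.\]
Then there are finitely many integral classes $\gamma_j\in\NM(X)$ such that, for every $B\in\cL(V)$ and every $\R$-divisor $M$ nef over $U$, the divisor $K_X+A+B+M$ is pseudo-effective over $U$ if and only if it is non-negative on every $\gamma_j$. In particular
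\[\{B\in\cL(V): K_X+A+B\text{ is pseudo-effective over }U\}\]
is a rational polytope.
\end{theorem}

The rationality of pseudo-effective thresholds follows at once.

\begin{corollary}\label{cor:threshold}
Let $(X,\Delta)$ be a projective KLT pair in characteristic $p>0$ with rational coefficients and with a log resolution. For every ample $\Q$-divisor $A$, the number $\inf\{t\geq0: K_X+\Delta+tA\text{ is pseudo-effective}\}$ is rational.
\end{corollary}

Our main result is Conjecture \ref{con:batyrev} with integral nef classes in place of movable curves.

\begin{theorem}\label{thm:batyrev}
Let $(X,\Delta)$ be a projective KLT pair of any dimension in characteristic $p>0$ which has a log resolution.
\begin{enumerate}
\item Every coextremal ray is spanned by an integral class $\gamma_i\in\NM(X)$, and
\[\NE(X)_{K_X+\Delta\geq0}+\NM(X)=\NE(X)_{K_X+\Delta\geq0}+\sum\R_{\geq0}\gamma_i.\]
\item For every ample $\R$-divisor $H$, only finitely many coextremal rays are $(K_X+\Delta+H)$-negative. Thus the rays accumulate only on $(K_X+\Delta)^\perp$.
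\end{enumerate}
\end{theorem}

This applies to all smooth projective varieties and, by \cite{CP}, to all projective KLT pairs of dimension $3$. Where minimal models are available, the rays contain actual curves.

\begin{corollary}\label{cor:threefolds}
Conjecture \ref{con:batyrev} holds for $3$-folds in characteristic $p>3$.
\end{corollary}

The KLT hypothesis cannot be weakened to PLT.

\begin{theorem}\label{thm:plt}
In every characteristic there are a smooth projective $3$-fold $X$, a smooth prime divisor $S$ and an ample $\Q$-divisor $H$ such that infinitely many coextremal rays of $(X,S)$ are $(K_X+S+H)$-negative.
\end{theorem}

\begin{remark}
Theorem \ref{thm:batyrev} falls short of Conjecture \ref{con:batyrev} in two respects. It assumes that the given pair has a log resolution, and outside Corollary \ref{cor:threefolds} we do not show that each ray contains the class of a movable curve. We also make no claim about the existence or finiteness of minimal models in higher dimensions.
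\end{remark}

{\bf Some remarks about the paper.}
Everything is deduced from the behaviour of a sequence of divisors $L_i$ on a fixed smooth variety. In Section 3 we find fibrations such that the sections of $L_i$ have bounded degree along the fibres, while $L_i$ is arbitrarily positive in the direction of the base. In Section 4 we show that if the $L_i$ are multiples of KLT adjoint divisors, then their volumes on the fibres are bounded. This replaces the boundedness of Fano varieties. Theorem \ref{thm:polytope} and Corollary \ref{cor:threshold} are proved in Section 5, Theorem \ref{thm:batyrev} and Corollary \ref{cor:threefolds} in Section 6, and Theorem \ref{thm:plt} in Section 7.

Several ideas are borrowed. Studying the subvariety swept out by curves of small Seshadri ratio goes back to work such as \cite{EKL95}; see also \cite{AI20}. Proving algebraicity of a formal germ by counting sections is as in \cite{Bos01}. The trace of Frobenius is used to produce adjoint sections as in \cite{MS14,CTX15}. Section 4 is modelled on Siu's method of extending pluricanonical forms \cite{Siu98}. The passage from coextremal rays to adjoint divisors follows \cite{Ara10,Leh12}.

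\section{Preliminaries}
The ground field $k$ is algebraically closed and, except in Section 7, of characteristic $p>0$. The letters $q,q_0,q_1,q_2$ denote powers of $p$. For singularities of pairs we follow \cite{KM98}; boundaries are effective $\R$-divisors and log resolutions are projective. We use standard properties of big divisors and volumes \cite{Laz04}. The cone $\NM(X)$ is the dual of the pseudo-effective cone $\Eff(X)$. It is also the closed cone spanned by movable curves (\cite{BDPP13}, \cite[Section 5]{Das}).

\begin{definition}
A \emph{coextremal ray} of $(X,\Delta)$ is a $(K_X+\Delta)$-negative extremal ray of the closed cone $\NE(X)_{K_X+\Delta\geq0}+\NM(X)$. By extremality it lies in $\NM(X)$.
\end{definition}

\begin{definition}
A linear subspace of $N^1(X)_\R$ is \emph{thin} if it is defined over $\Q$ and contains no big class.
\end{definition}

\subsection*{The trace of Frobenius}
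Let $Y$ be a smooth projective variety of dimension $n$ with function field $K$. For an integral divisor $B$ we regard $H^0(B)$ as the space of $s\in K$ with $\dv s+B\geq0$, together with $0$. Products and powers of subspaces of $K$ are spans of products, but for a field $E$ the symbol $E^q$ denotes the subfield of $q$-th powers.

Let $x_1,\dots,x_n$ be \'etale coordinates on an open subset of $Y$. Every $s\in K$ has a unique expansion
\[s=\sum_{0\leq a_1,\dots,a_n<q}c_a^q\,x^a,\qquad c_a\in K,\]
and on that open set the $c_a$ are regular wherever $s$ is. Put $T_q(s)=c_{(q-1,\dots,q-1)}$. Then $T_q(f^qs)=fT_q(s)$ and $T_qT_{q'}=T_{qq'}$. This map is the trace of Frobenius on $\omega_Y$, written in the basis $dx=dx_1\wedge\dots\wedge dx_n$. So, taking $K_Y=\dv(dx)$, we have
\begin{equation}\label{eq:trace}
T_q\bigl(H^0(qB-(q-1)K_Y)\bigr)\subseteq H^0(B).
\end{equation}

\begin{lemma}\label{lem:expansion}
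Let $G\geq0$ be an integral divisor with $x_1,\dots,x_n\in H^0(G)$ and $\dv(dx)\leq G$. If $s=\sum c_a^qx^a\in H^0(qB)$, then $c_a\in H^0(B+(n+1)G)$ for all $a$.
\end{lemma}

\begin{proof}
We have $c_a=T_q(s\prod x_l^{q-1-a_l})$, and the argument of $T_q$ lies in $H^0(qB+nqG)$. Now apply \eqref{eq:trace} to $B+(n+1)G$.
\end{proof}

\subsection*{Bounded sequences}
Fix a non-principal ultrafilter on $\mathbb N$. A statement holds \emph{for almost all $i$} if it holds on a member of the ultrafilter. For an algebraically closed field $\Omega\supseteq k$, the ultrapower $\Omega^*$ consists of sequences in $\Omega$ modulo equality for almost all $i$. It is an algebraically closed field.

A finite collection of varieties, morphisms and rational functions over $\Omega^*$ is defined over a finitely generated $k$-algebra $S\subseteq\Omega^*$. This inclusion comes from $\Omega$-points of $\Spec S$, indexed by $i$, almost all of which lie in any given non-empty open set. So an object $Z^*$ over $\Omega^*$ specializes to objects $Z_i$ over $\Omega$, and each constructible property of $Z^*$ holds for almost all $Z_i$. Sequences obtained in this way are called \emph{bounded}. We usually omit the index $i$, and a \emph{fixed} number is one independent of $i$.

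\section{A fibration attached to a sequence of divisors}
Let $Y$ be a smooth projective variety of dimension $n\geq1$ with function field $K$. Fix a very ample divisor $H_0\geq0$ and \'etale coordinates $x_1,\dots,x_n\in H^0(H_0)$ on $Y\setminus H_0$ with $\dv(dx)\leq H_0$. Any \'etale chart gives such data once $H_0$ is large enough. Put $\nu=n+2$.

For an integral divisor $L\geq H_0$ write $R_j=H^0(jL)$. The open set $Y_L=Y\setminus\Supp L$ is affine, with coordinate ring $R=\bigcup R_j$. By Lemma \ref{lem:expansion}, the coefficients $c_a$ of an element of $R_q$ lie in $R_\nu$. Taking $j\leq q<pj$ gives
\begin{equation}\label{eq:generation}
R_j\subseteq R_\nu^{\,2pj}\qquad(j\geq1).
\end{equation}

Let $\Omega\supseteq K$ be algebraically closed of infinite transcendence degree, and let $\eta\in Y(\Omega)$ be the point given by this inclusion. Write $R_{j,\Omega}=R_j\otimes_k\Omega$. For a subvariety $Z\subseteq Y_\Omega$, let $k_Z\supseteq k$ be its field of definition.

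\begin{theorem}\label{thm:fibration}
Let $L=L_i\geq H_0$ be a sequence of integral divisors on $Y$. There are fixed integers $d\geq0$, $C\geq1$, $q_0$ and a bounded sequence of $d$-dimensional subvarieties $Z\subseteq Y_\Omega$ with the following properties for almost all $i$.
\begin{enumerate}
\item $\eta$ is a generic point of $Z$ over $k_Z$, and $K_0:=k_Z^{q_0}$ is a subfield of $K$ of transcendence degree $n-d$ over $k$. If $d=0$, then $K_0=K$.
\item The $\Omega$-algebra $\cO(Z\cap Y_L)$ is generated by a fixed number of bounded rational functions on $Z$.
\item $\dim_{K_0}K_0R_j\leq Cj^d$ for all $j\geq1$.
\item There are a $k$-subspace $V_0\subseteq K_0$ containing $1$ and an element $s_0\neq0$ with $s_0V_0\subseteq R_C$.
\end{enumerate}
Moreover, for each $\delta>0$ and almost all $i$, the space $V_0^{\lfloor\delta q\rfloor}$ spans $K_0$ over $K_0^q$ for all $q\gg0$.
\end{theorem}

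\begin{proof}
The functions $\xi_l=x_l-x_l(\eta)$ are local parameters at $\eta$. Let $\hO=\Omega^*[[\xi]]$, with maximal ideal $\fm$. Let $\cR_j$ be the ultraproduct of the spaces $R_{j,\Omega}$, and $\cR=\bigcup\cR_j$. This $\Omega^*$-algebra contains $\cR':=\cO((Y\setminus H_0)_{\Omega^*})$. Taking Taylor coefficients at $\eta$ defines a homomorphism $\cR\to\hO$, $s\mapsto\hat s$.

For $M\geq1$ let $\fa_M\subseteq\hO$ be the ideal generated by those $\hat s$ with $s\in\cR_\nu$ and $\hat s\in\fm^M$. Put
\[d=\max_M\dim\hO/\fa_M.\]
Fix $M$ attaining the maximum, and a prime $\fp\supseteq\fa_M$ with $\dim\hO/\fp=d$. We record two facts.

\begin{enumerate}
\item[(A)] There is no fixed $M'$ such that, for almost all $i$, all $s\in R_{\nu,\Omega}$ with $\ord_\eta s\geq M'$ vanish on a common subvariety through $\eta$ of dimension $>d$.
\item[(B)] If $s\in R_{q,\Omega}$ and $\ord_\eta s\geq(M+n)q$, then $s=\sum c_a^q\xi^a$ with $c_a\in R_{\nu,\Omega}$ and $\ord_\eta c_a\geq M$.
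\end{enumerate}

If (A) failed, $\hO/(\fa_{M'}+\fm^l)$ would have length at least $\binom{l+d}{d+1}$ for every $l$, contradicting the choice of $d$. Fact (B) follows from Lemma \ref{lem:expansion} and the formula $\ord_\eta s=\min_a(q\ord_\eta c_a+|a|)$. By (B),
\begin{equation}\label{eq:power}
s\in\cR_q,\quad\hat s\in\fm^{(M+n)q}\quad\Longrightarrow\quad\hat s\in\fp^q.
\end{equation}
In particular each $\cR_j$ has finite dimensional image in $\hO/\fp$.

\medskip\noindent\textbf{Step 1.} \emph{The image of $\cR$ in $\hO/\fp$ has transcendence degree at most $d$.}

Since $\fp$ is minimal over $\fa_M$, there are $u_1,\dots,u_{n-d}\in\cR_\nu$ whose Taylor series form a system of parameters of the regular local ring $\hO_\fp$. Let $I$ be the ideal they generate, and choose $c$ with $\fp^c\hO_\fp\subseteq I$. Suppose that $y_0,\dots,y_d\in\cR$ are algebraically independent over $\Omega^*$ modulo $\fp$.

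Let $P\neq0$ be a polynomial over $\Omega^*$ of degree at most $l$ in $n+1$ variables. Regard $P(\hat y,\hat u)$ as a polynomial in the regular sequence $\hat u$. Its non-zero coefficients are units of $\hO_\fp$, so $P(\hat y,\hat u)\notin I^{l+1}$. On the other hand, all these $P(y,u)$ lie in $\cR_q$ for some $q=O(l)$ with $q\geq c(l+1)$. The polynomials form a space of dimension at least $l^{n+1}/(n+1)!$, while membership in $\fm^{(M+n)q}$ imposes $O(l^n)$ conditions. For $l\gg0$, \eqref{eq:power} therefore gives $P\neq0$ with $P(\hat y,\hat u)\in\fp^q\subseteq I^{l+1}$, a contradiction.

Let $Z^*\subseteq Y_{\Omega^*}$ be the subvariety defined by $\fp\cap\cR'$, and let $Z$ denote its specializations. We have just shown that $\dim Z^*\leq d$. As $\hO/\fp$ is a quotient of $\hO_{Z^*,\eta}$, equality holds, and $\fp$ is a formal branch of $Z^*$ at $\eta$.

\medskip\noindent\textbf{Step 2.} \emph{For $s\in\cR$, we have $\hat s\in\fp$ if and only if $s|_Z=0$ for almost all $i$.}

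The `if' part and the case $d=0$ are clear. Let $d>0$. The branch $\fp$ determines a point of the normalization of $Z^*$. Let $\zeta$ be a general point of an exceptional divisor of the normalized blow-up of that point. Then $\zeta$ is a smooth point, and $\fp$ maps to zero in its completed local ring.

Choose \'etale coordinates $y_1,\dots,y_n$ on $Y_{\Omega^*}$ near the generic point of $Z^*$ such that $y_1,\dots,y_d$ restrict to local parameters at $\zeta$ and $y_{d+1},\dots,y_n$ vanish on $Z^*$. Apply Lemma \ref{lem:expansion} to these coordinates, with a divisor $G$ not containing $Z^*$. We obtain a fixed $j'$ and an element $h\in\cR'$ with $h|_{Z^*}\neq0$ such that, for almost all $i$ and \emph{all} $q$, the coefficients of any $\sum c_a^qy^a\in R_{q,\Omega}$ satisfy $hc_a\in R_{j',\Omega}$.

Suppose that $s\in\cR_j$ and $\hat s\in\fp$, but $s|_Z\neq0$ for almost all $i$. Then $N_i=\ord_\zeta(s|_Z)$ is finite and exceeds any fixed number for almost all $i$. Fix $l\geq1$ and choose $q$, depending on $i$, with $l\leq N_i/q<pl$. Then $q\geq j$ for almost all $i$. Expand $s=\sum c_a^qy^a$ and restrict to $Z$, where only monomials in $y_1,\dots,y_d$ survive. The smallest order at $\zeta$ of the corresponding $c_a|_Z$ lies between $l-n$ and $pl$.

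Multiplying by $h$ and varying $l$, we get elements of $\cR_{j'}$ with arbitrarily large finite order at $\zeta$. This is impossible, because $\cR_{j'}$ has finite dimensional image in $\hO/\fp$. Step 2 follows, and in particular:

\begin{enumerate}
\item[(C)] For almost all $i$, every $s\in R_{\nu,\Omega}$ with $\ord_\eta s\geq M$ vanishes on $Z$.
\end{enumerate}

\medskip\noindent\textbf{Step 3.} \emph{Proof of (2).}

Let $s\in\cR$. By Steps 1 and 2, $s|_Z$ satisfies a polynomial equation with coefficients in $\cR'$ whose leading coefficient $h$ is non-zero on $Z$. So $hs$ is a section of a fixed multiple of $H_0$ on the normalization of $Z$. Hence $s|_Z$ is bounded.

Fix $c\geq\nu$ such that $\fp\cap\cR'$ is generated by sections of $cH_0$. By (B) and (C), the dimension $\rho$ of $R_{c,\Omega}|_Z$ is bounded, so we may take it to be fixed. Choose $b_1,\dots,b_\rho\in R_c$ restricting to a basis. By \eqref{eq:generation} they generate $\cO(Z\cap Y_L)$, which proves (2). Since they are bounded, \eqref{eq:generation} also gives a fixed $C'$ with
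\begin{equation}\label{eq:hilbert}
\dim_\Omega R_{j,\Omega}|_Z\leq C'j^d\qquad(j\geq1).
\end{equation}

Define $k$-linear maps $\kappa_l:R_c\to\Omega$ by $s|_Z=\sum_l\kappa_l(s)b_l|_Z$. The functions $s-\sum\kappa_l(s)b_l$ generate the ideal of $Z\cap Y_L$. Hence $k_Z$ is generated over $k$ by the $\kappa_l(s)$.

\medskip\noindent\textbf{Step 4.} \emph{For almost all $i$, the point $\eta$ is generic on $Z$ over $k_Z$, and every element of $k_Z$ is purely inseparable over $K$.}

We claim that $\varphi(Z)=Z$ whenever $\varphi\in\Aut(\Omega/k)$ and $\varphi(\eta)$ is a generic point of $Z$ over $k_Z$. Suppose that for almost all $i$ some $\varphi$ violates this. Let $Z'$ be the closure of the union of the $\psi\varphi(Z)$ for $\psi\in\Aut(\Omega/\overline{k_Z})$. This is the smallest closed set defined over $\overline{k_Z}$ that contains $\varphi(Z)$. So it is irreducible and contains both $Z$ and $\varphi(Z)$, whence $\dim Z'>d$.

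Fix $q\geq\max(M,\nu)$, and let $s\in R_{\nu,\Omega}$ have order at least $(M+n)q$ at $\eta$. By (B) and (C), $s$ has order at least $q\geq M$ at every point of $Z\cap Y_L$, in particular at each $\psi\varphi(\eta)$. Applying (C) to $(\psi\varphi)^{-1}s$ shows that $s$ vanishes on $\psi\varphi(Z)$. So $s$ vanishes on $Z'$, contradicting (A). This proves the claim.

A generic point of $Z$ over $k_Z$ is generic in $Y$ over $k$, since $\eta\in Z$. It therefore has the form $\varphi(\eta)$. By the claim $\varphi(Z)=Z$, so $\eta$ is itself generic on $Z$. The claim now applies to all of $\Aut(\Omega/K)$. This group thus fixes every $\kappa_l(s)$, as required.

\medskip\noindent\textbf{Step 5.} \emph{Proof of (1), (3) and (4).}

Let $K^*\subseteq\Omega^*$ be the ultrapower of $K$. Let $K_1\subseteq K^*$ be the field of quotients $s/s'$ of sequences $s,s'\in R_j$, where $j$ is any fixed integer. Since $Y$ is normal, an element of $K$ satisfying a monic equation with coefficients in $R_j$ lies in $R_j$. It follows that $K_1$ is algebraically closed in $K^*$.

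The Taylor coefficients of a sequence $s\in R_j$ lie in $K_1$. Indeed, for fixed $q\geq j$ write $s=\sum c_a^qx^a$ with $c_a\in R_\nu$; then $\hat s\equiv\sum c_a(\eta)^q(x(\eta)+\xi)^a$ modulo $\fm^q$. Modulo any power of $\fm$, the image of $\cR_\nu$ is spanned by such series. So $\Aut(\Omega^*/K_1)$, acting on coefficients, preserves $\fa_M$ and permutes its finitely many minimal primes.

For a sequence $s\in R_c$, Step 2 shows that the $\kappa_l(s)\in\Omega^*$ are uniquely determined by $\hat s\equiv\sum\kappa_l(s)\hat b_l$ modulo $\fp$. So they are fixed by the stabilizer of $\fp$. They have finite orbits, and hence are algebraic over $K_1$.

As the sequence $s$ is arbitrary, the degrees over $K$ of all the $\kappa_l(s)$ are bounded by a fixed number for almost all $i$. By Step 4 there is a fixed $q_0$ with $K_0=k_Z^{q_0}\subseteq K$, and we take the least one. If $d=0$, then $k_Z=K$ and $q_0=1$. The transcendence degree of $k_Z$ is $n-d$, because $\eta$ is generic on $Z$. This proves (1). Moreover $\dim_{k_Z}k_ZR_j=\dim_\Omega R_{j,\Omega}|_Z$ and $[k_Z:K_0]=q_0^{n-d}$, so \eqref{eq:hilbert} gives (3).

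Let $V_0$ be the $k$-span of all $\kappa_l(s)^{q_0}$ with $s\in R_c$. It contains $\kappa_1(b_1)^{q_0}=1$ and generates $K_0$. A general $g\in V_0$ has the largest polar divisor on $Y$ among all elements of $V_0$. We can write $g=\sum_{l=1}^\rho\kappa_l(s_l)^{q_0}$. So the sequence $g\in K^*$ is algebraic over $K_1$, and hence lies in $K_1$. After increasing $C$, we have $g=s/s_0$ with $s,s_0\in R_C$. Then $s_0V_0\subseteq R_C$, which is (4).

\medskip\noindent\textbf{Step 6.} \emph{Proof of the last assertion.}

We may assume $d<n$. Let $W$ be the closed image of the rational map from $Y$ to projective space given by $V_0$. Its function field is $K_0$. The image $w\in W(\Omega)$ of $\eta$ is a smooth point, with ideal $\fn=\ker(K_0\otimes_k\Omega\to\Omega)$.

For $s\in R_c$, evaluation at $\eta$ gives $s^{q_0}=\sum\kappa_l(s)^{q_0}b_l^{q_0}$ in $K$. Hence for $s\in R_{c,\Omega}$ we have
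\[s^{q_0}=\sum_lg_l(s)\,b_l^{q_0}\quad\text{in }K\otimes_k\Omega,\qquad g_l(s)\in V_0\otimes_k\Omega,\]
and $g_l(s)\in\fn$ if $s|_Z=0$. By (1) the $b_l^{q_0}$ are linearly independent over $K_0$. So they are part of a basis of the free $(K_0\otimes\Omega)$-module $K\otimes\Omega$.

Fix $q\geq\nu$, and let $s\in R_{\nu,\Omega}$ have order at least $(M+n)q$ at $\eta$. By (B) and (C) we have $s^{q_0}\in\fn^q(K\otimes\Omega)$, and therefore $g_l(s)\in\fn^q$. Suppose that a curve $\Lambda\subseteq W_\Omega$ satisfies $\deg\Lambda<q\mult_w\Lambda$. Then the linear forms $g_l(s)$ vanish on $\Lambda$. So every such $s$ vanishes on the preimage of $\Lambda$, which has dimension $d+1$ at $\eta$. By (A), for almost all $i$ there is no such curve.

Thus for almost all $i$ the Seshadri constant of $\cO_W(1)$ at $w$ exceeds $n/\delta$. By Seshadri's criterion and Serre vanishing on the blow-up of $w$, the space $H^0(W,\cO(\lfloor\delta q\rfloor))\otimes\Omega=V_0^{\lfloor\delta q\rfloor}\otimes\Omega$ surjects onto $\cO_w/\fn^{nq}$ for $q\gg0$. It then surjects onto $\cO_w/\fn^{[q]}=K_0\otimes_{K_0^q}\Omega$, where $\fn^{[q]}$ is generated by the $q$-th powers of elements of $\fn$. This is the assertion.
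\end{proof}

\section{Adjoint divisors on the generic fibre}
We keep $Y$, $H_0$ and $\nu$. Fix a reduced simple normal crossing divisor $\Sigma$ on $Y$ and a number $0\leq\theta<1$.

\begin{definition}
An integral divisor $L\geq H_0$ is \emph{adjoint} if $\frac1mL-K_Y-\Gamma$ is ample for some integer $m>0$ prime to $p$ and some $\R$-divisor $0\leq\Gamma\leq\theta\Sigma$.
\end{definition}

Let $k\subseteq K_0\subseteq K$ be a field of transcendence degree $n-d$ over $k$. Put $\cA=K_0R\subseteq K$, and let $F\subseteq Y_{K_0}$ be the closure of $\Spec\cA$. It is a projective $K_0$-variety of dimension $d$ with function field $K$.

\begin{theorem}\label{thm:extension}
For every integer $C\geq1$ there is $\delta>0$ with the following property. Let $L$ be adjoint, and assume that:
\begin{enumerate}
\item $\dim_{K_0}K_0R_j\leq Cj^d$ for all $j\geq1$;
\item there are a $k$-subspace $1\in V_0\subseteq K_0$ and $s_0\neq0$ such that $s_0V_0\subseteq R_C$, and $V_0^{\lfloor\delta q\rfloor}$ spans $K_0$ over $K_0^q$ for all $q\gg0$.
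\end{enumerate}
Then $\vol(L|_F)\leq d!\,(2p\nu)^dC$.
\end{theorem}

Hypothesis (1) concerns only the sections that come from $Y$, whereas the conclusion bounds all sections on $F$.

A \emph{semivaluation} $v$ of $\cA$ is a real valuation, trivial on $K_0$, of the residue field of a point $y_v\in\Spec\cA$. It assigns a value in $\R\cup\{\infty\}$ to each function regular at $y_v$, and it has a centre on $F$, hence on $Y$. For a divisor $B$ on $Y$ whose support avoids $y_v$, we define $v(B)$ using local equations at the centre.

Let $\cM$ be the set of semivaluations with $v(s)\geq-j$ for all $j\geq0$ and $s\in R_j$. This is the Berkovich spectrum of $\cA$ for the norm $\|s\|=\exp\min\{j:s\in K_0R_j\}$. By \cite[Theorems 1.2.1 and 1.3.1]{Ber90}, $\cM$ is compact for pointwise convergence, and for $0\neq s\in\cA$,
\begin{equation}\label{eq:spectral}
\max_{v\in\cM}\,(-v(s))=\lim_{l\to\infty}\frac1l\min\{j:s^l\in K_0R_j\}.
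\end{equation}

Cover $Y$ by finitely many \emph{charts}. A chart is the complement of a very ample divisor $H'\geq0$, with \'etale coordinates $z_1,\dots,z_n$ such that $\Sigma\leq\dv(z_1\cdots z_n)$ on it. When working with a chart, we define $T_q$ and $K_Y=\dv(dz)$ by its coordinates.

The next lemma is an Izumi-type inequality, in which $\tau/(q_1-1)$ plays the role of the log discrepancy of $v$.

\begin{lemma}\label{lem:izumi}
There is $q_1>1$, depending only on $C$, $H_0$ and the charts, with the following property. Assume (1) of Theorem \ref{thm:extension}, and let $\mathcal B$ consist of a non-zero $s_0\in R_C$ and a basis of $R_\nu$. For each chart there is a finite set $\cG\subseteq K_0[z]$ such that $T_{q_1}(g)=1$ for all $g\in\cG$, and $\tau=\max_{g\in\cG}v(g)$ satisfies
\[\tau\geq(q_1-1)\,v(z_1\cdots z_n),\qquad\tau\geq|v(s)|\quad(s\in\mathcal B)\]
for every semivaluation $v$ centred in the chart and finite on $\cG\cup\mathcal B$.
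\end{lemma}

\begin{proof}
Choose $c_0$ such that each chart has a function $h\neq0$ with $h,hz_1,\dots,hz_n\in H^0(c_0H_0)$. Put $c=\max(C,\nu)+nc_0$ and take $q_1\geq Cc^n$.

Let $s\in\mathcal B$. The $(q_1+1)q_1^n$ elements $h^{nq_1}s^jz^a$, with $0\leq j\leq q_1$ and $0\leq a_l<q_1$, lie in $K_0R_{cq_1}$. This space has dimension at most $C(cq_1)^dq_1^{n-d}\leq q_1^{n+1}$ over $K_0^{q_1}$. So there is a relation
\[\sum_jg_js^j=0,\qquad g_j=\sum_a\lambda_{ja}^{q_1}z^a,\quad\lambda_{ja}\in K_0,\]
in which not all $g_j$ vanish. For each $g_j\neq0$ choose $a$ with $\lambda_{ja}\neq0$, and put $\lambda_{ja}^{-q_1}g_j\prod z_l^{q_1-1-a_l}$ in $\cG$. Do this for all $s\in\mathcal B$, and add $(z_1\cdots z_n)^{q_1-1}$. All these elements have trace $1$.

For $g_j\neq0$ we have $0\leq v(g_j)\leq\tau$. Two non-zero terms of the relation must have the same value, so $|v(s)|\leq\tau$.
\end{proof}

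\begin{proof}[Proof of Theorem \ref{thm:extension}]
Choose $\beta\in\Z_{(p)}$ with
\[0<\beta\leq\frac{1-\theta}{q_1(1+2pC)},\]
and put $\delta=\beta/(2p)$. We will prove the following.

\medskip\noindent\textbf{Claim.} If $0\neq t\in H^0(F,j_0L)$ with $j_0\geq1$, and $v_0\in\cM$ is a valuation of $K$, then $v_0(t)\geq-j_0$.

\medskip
Assume the Claim. By \eqref{eq:generation} and rescaling, every real valuation $v_0$ of $K/K_0$ satisfies $v_0(t)\geq2pj_0\min v_0(R_\nu)$. So $t$ is a section of $\cO(2pj_0)$ on the normalization of $\operatorname{Proj}\bigoplus_jK_0R_\nu^j$. By (1) this variety has degree at most $d!\,C\nu^d$, and the theorem follows.

To prove the Claim, suppose that $v_0(t)<-j_0$. After a small perturbation, the coefficients of $\Gamma$ lie in $\Z_{(p)}$. Put $A=\frac1mL-K_Y-\Gamma$, and choose $l_0>0$ prime to $p$ with $l_0A$ integral and base point free.

\medskip\noindent\textbf{Step 1.} \emph{Choice of a semivaluation.}

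Consider the following finite list of functions: the set $\mathcal B$ and, for each chart, the $z_l$, the set $\cG$, a basis of $H^0(l_0A)$, and a basis $\mathcal U\ni1$ of $H^0(H')$. Choose non-zero $t_1=t,t_2,\dots,t_r\in\cA$ such that every function on the list is a Laurent monomial in the $t_l$. We also require that one $t_l$ vanish along $\Sigma$ and all the divisors $H'$ inside $Y_L$. For $\mathbf e\in\R_{>0}^r$ put
\[\Phi(\mathbf e)=\max_{v\in\cM}\Bigl(-\sum e_l\,v(t_l)\Bigr).\]
This function is finite, convex and homogeneous, so it is differentiable on a dense set. Take a point $\mathbf e$ of differentiability close to $(1,0,\dots,0)$, and $v\in\cM$ attaining the maximum there. Then all $v(t_l)$ are finite. We have $\Phi(\mathbf e)\geq-\sum e_lv_0(t_l)$, and each $-v(t_l)$ is bounded above on $\cM$. So for $\mathbf e$ close enough, $\Phi(\mathbf e)>0$ and $v(t)<-j_0$. Since $t$ is a section of $j_0L$ on $F$, we have $v(t)+j_0v(L)\geq0$. Therefore
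\begin{equation}\label{eq:vL}
v(L)>1.
\end{equation}

The linear function defined by $v$ supports $\Phi$ at $\mathbf e$, so it is the differential there. By homogeneity,
\begin{equation}\label{eq:peak}
\Phi(\mathbf a)=-\sum a_l\,v(t_l)+o(1)\qquad\text{for }\mathbf a=\lambda\mathbf e+O(1),\ \lambda\to\infty.
\end{equation}

\medskip\noindent\textbf{Step 2.} \emph{The use of $\theta<1$.}

Fix a chart containing the centre of $v$, and $g\in\cG$ with $v(g)=\tau$. By Lemma \ref{lem:izumi} and \eqref{eq:generation}, $v\geq-2p\tau j$ on $R_j$. No multiple $cv$ with $c>1$ lies in $\cM$, because $v$ attains the positive maximum $\Phi(\mathbf e)$. Hence $2p\tau\geq1$.

Let $\sigma$ be a member of the basis of $H^0(l_0A)$ that generates $\cO(l_0A)$ at the centre. Since $K_Y$ is zero on the chart, $v(\sigma)/l_0=v(\Gamma)-v(L)/m$. Consider
\[\psi=g^{1/(q_1-1)}\,\sigma^{-1/l_0}\,s_0^{-\beta},\]
a formal monomial in the $t_l$ with exponents in $\Z_{(p)}$. Lemma \ref{lem:izumi} gives $v(\Gamma)\leq\theta\tau/(q_1-1)$ and $v(s_0)\leq\tau$. Therefore
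\[\ve:=v(\psi)-\frac1m-\beta C\ \geq\ \frac{(1-\theta)\tau}{q_1-1}-\beta(1+2pC)\tau+\frac{v(L)-1}{m}\ >\ 0.\]

\medskip\noindent\textbf{Step 3.} \emph{Construction of global sections.}

The subgroup of $\R/\Z$ generated by the $v(t_l)$ is finite or dense. In either case, each of its elements can be moved into $[0,\ve/2)$ by adding one of finitely many elements of the subgroup. So for large $\lambda$ we can choose $\mathbf a=\lambda\mathbf e+O(1)$ in $\Z^r$ and an integer $j$ such that $s=\prod t_l^{a_l}$ satisfies
\[j\leq-v(s)<j+\ve/2.\]
Put $b=j-\frac1m-\beta C$. For $u\in\mathcal U$ we have $v(u)\geq0$, and hence $-v(su\psi)<b-\ve/2$. Fix $\lambda$ so large that all $su$ and $su\psi$ have positive exponents and, by \eqref{eq:peak}, $\Phi<b$ at the exponent of each $su\psi$.

Choose a power $q_2$ of $q_1$ such that $q_2-1>0$ is divisible by $m$, $l_0$ and the denominator of $\beta$. Let $q$ be a large power of $q_2$. By \eqref{eq:spectral},
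\begin{equation}\label{eq:member}
su\,(su\psi)^{q-1}\in K_0R_{(q-1)b}\qquad(u\in\mathcal U).
\end{equation}
Define $k$-subspaces of $K$ by
\[\cH=\sigma^{(q-1)/l_0}\,(s_0V_0)^{\beta(q-1)}\,R_{(q-1)b},\qquad\cW=T_q(\cH).\]
Since $\Gamma\geq0$, we have $\cH\subseteq H^0((q-1)(jL-K_Y))$. So $\cW\subseteq R_j$ by \eqref{eq:trace}.

As $\delta pq\leq\beta(q-1)$, the space $V_0^{\beta(q-1)}$ spans $K_0$ over $K_0^{pq}$. Hence $K_0\cH=K_0^q\cH=K_0^{pq}\cH$, and applying $T_q$ gives $T_q(K_0\cH)=K_0\cW=K_0^p\cW$. By \eqref{eq:member}, $K_0\cH$ contains $(su)^qg^{(q-1)/(q_1-1)}$. Iterating $T_{q_1}(g)=1$ shows that the trace of this element is $su$. We conclude that
\begin{equation}\label{eq:W}
su\in K_0\cW=K_0^p\cW\quad(u\in\mathcal U),\qquad\cW\subseteq R_j.
\end{equation}

\medskip\noindent\textbf{Step 4.} \emph{The contradiction.}

We have $v\geq-j$ on $K_0R_j$ and $v(s)\leq-j$. So $v(s)=-j$, and $v(w)=-j$ for some $w\in\cW$. Let $B=k[\cW/w]$. Then $v\geq0$ on $K_0B$. Let $B'$ be the localization of $K_0B$ at the prime $\{v>0\}$. By \eqref{eq:W}, $B'$ contains each $u=(su/w)/(s/w)$.

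Also by \eqref{eq:W}, $K_0B=K_0^pB$, so the module of differentials of $B'$ over $B$ is zero. As $B'$ is essentially of finite type over $B$, it is a local ring of a quasi-finite $B$-scheme. By Zariski's main theorem, $B'$ is a localization of the integral closure of $B$ in $B'$. So there is $f\in B'$ with $v(f)=0$ such that $fu$ is integral over $B$ for every $u\in\mathcal U$.

The functions $fu$ have poles on $Y$ only along the effective divisor $\dv w+jL$. So for $l\gg0$ the element $s'=fw^l$ satisfies $s'u\in R_{jl}$ for all $u\in\mathcal U$. Since $|H'|$ is base point free, this means that $s'\in H^0(jlL-H')$. Moreover $v(s')=-jl$.

Finally choose $\mu>0$ with $|L+\mu H'|$ base point free, and $s''\in H^0(L+\mu H')$ generating at the centre of $v$. Then $v(s'')=-v(L)$, because $v(H')=0$. The element $(s')^\mu s''$ lies in $R_{\mu jl+1}$ and has value $-\mu jl-v(L)$. By \eqref{eq:vL} this contradicts $v\in\cM$.
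\end{proof}

\section{Finiteness of supporting hyperplanes}
We first combine the two preceding theorems, keeping $Y$, $H_0$, $\Sigma$ and $\theta$.

\begin{proposition}\label{pro:distance}
For $\ve>0$, let $\cS_\ve$ be the set of adjoint divisors $L$ such that $K_Y+\ve L$ is not pseudo-effective. Then the classes in $\cS_\ve$ lie within bounded distance of a finite union of thin subspaces of $N^1(Y)_\R$.
\end{proposition}

\begin{proof}
There are only countably many thin subspaces. So if the statement fails, there is a sequence $L=L_i\in\cS_\ve$ whose distance from each thin subspace tends to infinity. Apply Theorem \ref{thm:fibration} to this sequence.

Suppose first that $d=0$, so that $K_0=K$. Take $\delta=\ve/(2C)$ and $l=C\lfloor\delta q\rfloor$. For almost all $i$ and $q\gg0$, the space $R_l$ spans $K$ over $K^q$. That is, $\mathrm{Fr}_*\cO_Y(lL)$ is generically generated by global sections, where $\mathrm{Fr}$ is the $q$-th power Frobenius. So its determinant is effective. From $c_1(\mathrm{Fr}_*\cO_Y(B))\equiv c_1(\mathrm{Fr}_*\cO_Y)+q^{n-1}B$ and $(\mathrm{Fr}_*\cO_Y)^\vee\cong\mathrm{Fr}_*\cO_Y((1-q)K_Y)$, this determinant has class
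\[q^{n-1}\Bigl(lL+\frac{q-1}2K_Y\Bigr).\]
Letting $q\to\infty$ shows that $K_Y+\ve L$ is pseudo-effective, a contradiction.

Thus $d\geq1$. By Theorem \ref{thm:extension}, $\vol(L|_F)$ is bounded. Over an affine open set $\Spec B\subseteq Y$, the $k_Z$-model of $Z$ has coordinate ring $k_ZB\subseteq\Omega$, and $F$ has coordinate ring $K_0B$. Taking $q_0$-th powers therefore gives $h^0(Z,jL)\leq h^0(F,q_0jL)$. So $\vol(L|_Z)$ is bounded.

By \cite{dJ96} there is a generically finite surjection $\widetilde Z^*\to Z^*$ from a smooth projective variety. Let $E_1,\dots,E_r$ be the components of the polar divisors on $\widetilde Z^*$ of the generators in Theorem \ref{thm:fibration}(2). On the specialization $\widetilde Z$, the generic point of every other prime divisor maps into $Y_L$. Hence
\[L|_{\widetilde Z}=\sum a_lE_l,\qquad a_l\geq0,\]
where the $a_l$ depend on $i$. Let $J$ be the set of $l$ for which $a_l\to\infty$ along the ultrafilter. The other $a_l$ are bounded for almost all $i$. Let $\Lambda$ be the kernel of
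\[N^1(Y)_\R\longrightarrow N^1(\widetilde Z^*)_\R\big/\langle E_l:l\in J\rangle.\]
It is a rational subspace. Numerical triviality of a line bundle is constant in a connected smooth projective family. So the numerical relations among the $E_l$ and the classes from $Y$ are the same on $\widetilde Z^*$ and on almost all $\widetilde Z$. Thus the images of almost all $L_i$ under the displayed map are bounded, and these $L_i$ stay within bounded distance of $\Lambda$.

By the choice of the sequence, $\Lambda$ is not thin. So it contains a class $A+B$, with $A$ ample and $B\geq0$ on $Y$. As $\eta\in Z$, the support of $B$ does not contain $Z$. For any fixed $\mu>0$ and almost all $i$, the class $(L-\mu A-\mu B)|_{\widetilde Z}$ is a non-negative combination of the $E_l$. Hence $\vol(L|_{\widetilde Z})\geq\mu^d(A|_{\widetilde Z^*})^d$. Since $d\geq1$ and $\mu$ is arbitrary, this contradicts the bound on $\vol(L|_Z)$.
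\end{proof}

\begin{theorem}\label{thm:finite}
Let $X$ be a normal projective variety and $S$ a reduced divisor such that $(X,S)$ has a log resolution. Let $\cP$ be a compact set of divisors $\Delta\geq0$ supported on $S$ with $(X,\Delta)$ KLT, and let $H$ be an ample $\R$-divisor. Then there is a finite union of thin subspaces of $N^1(X)_\R$ containing every pseudo-effective class $D$ that satisfies, for some $\Delta\in\cP$,
\begin{equation}\label{eq:star}
\begin{gathered}
D-(K_X+\Delta)\text{ is nef, and}\\
K_X+\Delta+H+tD\text{ is not big for any }t\geq0.
\end{gathered}
\end{equation}
\end{theorem}

\begin{proof}
Let $f:Y\to X$ be a log resolution and $\Sigma=f^{-1}_*S+\Ex(f)$. By compactness there is $\theta<1$ such that, for every $\Delta\in\cP$, the divisor $\Gamma=f_*^{-1}\Delta+\theta\Ex(f)$ satisfies $0\leq\Gamma\leq\theta\Sigma$ and
\[K_Y+\Gamma=f^*(K_X+\Delta)+E,\qquad E\geq0,\quad\Supp E=\Ex(f).\]
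For $D$ as in the statement put $D_Y=f^*D+E$.

For each $m>0$ prime to $p$, choose an integral divisor $L'$ such that $L'-mD_Y$ is ample and lies in a bounded set of classes independent of $D$, $\Delta$ and $m$. Then $L'$ is big, so $H^0(qL')\neq0$ for $q\gg0$. By Lemma \ref{lem:expansion}, $H^0(L'+(n+1)H_0)\neq0$. So there is a divisor $L_m\geq H_0$ with $L_m\sim L'+\nu H_0$. The classes $B_m=L_m-mD_Y$ are ample and uniformly bounded. As $D_Y-K_Y-\Gamma$ is nef, $L_m$ is adjoint.

Since $f^*H$ is big, there is a uniform $\ve>0$ with $f^*H-\ve B_m$ big. If $K_Y+\ve L_m$ were pseudo-effective, then adding $\Gamma+f^*H-\ve B_m$ would show that
\[f^*(K_X+\Delta+H+\ve mD)+(1+\ve m)E\]
is big. Since $E$ is exceptional, this contradicts \eqref{eq:star}. So $L_m\in\cS_\ve$. Therefore $D_Y=\lim L_m/m$ lies in one of the finitely many thin subspaces $\Lambda$ of Proposition \ref{pro:distance}.

For each $\Lambda$ that contains some $D_Y$, let $\Lambda'$ be the preimage under $f^*$ of the span of $\Lambda$ and the exceptional divisors. These rational subspaces cover all the classes $D$. Suppose that $N\in\Lambda'$ is big, say $f^*N+E'\in\Lambda$ with $E'$ exceptional. Then $f^*N+E'+tD_Y\in\Lambda$ is big for $t\gg0$, which is impossible. So $\Lambda'$ is thin.
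\end{proof}

\begin{corollary}\label{cor:hyperplanes}
In Theorem \ref{thm:finite}, let $O\subseteq N^1(X)_\R$ be an open set such that every $D\in O\cap\partial\Eff(X)$ satisfies \eqref{eq:star} for some $\Delta\in\cP$. Then there are finitely many non-zero integral classes $\gamma_j\in\NM(X)$ with $O\cap\partial\Eff(X)\subseteq\bigcup\gamma_j^\perp$.
\end{corollary}

\begin{proof}
The set $O\cap\partial\Eff(X)$ is a topological manifold of dimension $\rho(X)-1$, covered by finitely many thin subspaces. Those of codimension at least $2$ meet it in a nowhere dense set, so the hyperplanes among them already cover it. A thin hyperplane has the form $\gamma^\perp$ with $\gamma\in\NM(X)$ integral.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polytope}]
Let $G$ be the pullback of an ample divisor on $U$. The classes we construct will be $G$-trivial, so we may add a multiple of $G$ to $A$ and assume that $A$ is ample. The log resolution shows that $\cL(V)$ is a rational polytope. Choose $0<\ve<1$ and an ample divisor $H$ such that $A+\ve(B-\Delta_0)-H$ is ample for all $B\in\cL(V)$. Let $\cP$ consist of the KLT boundaries $(1-\ve)B+\ve\Delta_0$, and put
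\[O=\{D: D-(K_X+\Delta+H)\text{ is ample for some }\Delta\in\cP\}.\]
This open set contains every $K_X+A+B$ and is stable under adding nef classes.

If $D\in O$ is not big, then $K_X+\Delta+H+tD$ is $(t+1)D$ minus an ample class, so \eqref{eq:star} holds. Let $\gamma_j$ be given by Corollary \ref{cor:hyperplanes}. If $D\in O$ is not pseudo-effective, then $D+tH\in O\cap\partial\Eff(X)$ for some $t>0$, and so $D\cdot\gamma_j<0$ for some $j$. Thus a class in $O$ is pseudo-effective exactly when it is non-negative on all $\gamma_j$.

Now $D=K_X+A+B+M$ is pseudo-effective over $U$ if and only if, for every $\ve'>0$, the class $D+\ve'H+tG$ is pseudo-effective for $t\gg0$. These classes lie in $O$, because $M+\ve'H+tG$ is ample for $t\gg0$. So the condition holds if and only if $D\cdot\gamma_j\geq0$ for those $j$ with $G\cdot\gamma_j=0$. We keep only these classes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:threshold}]
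We may assume that the threshold $t_0$ is positive. Choose a rational $0<\ve<t_0$. Apply Theorem \ref{thm:polytope} with $U$ a point, $V=\{\Delta\}$, the ample divisor $\ve A$ and $M=(t-\ve)A$. It gives $(K_X+\Delta+t_0A)\cdot\gamma=0$ for a non-zero integral class $\gamma\in\NM(X)$. As $A\cdot\gamma>0$, the number $t_0$ is rational.
\end{proof}

\section{The structure of the nef cone of curves}
In this section $\cC=\NE(X)_{K_X+\Delta\geq0}+\NM(X)$. It is a closed convex cone containing no line.

\begin{proof}[Proof of Theorem \ref{thm:batyrev}]
Fix an ample $H$. Let $O$ be the open set of classes $D$ such that $D-(K_X+\Delta)$ is ample and $t'D-(K_X+\Delta+H)$ is big for some $t'>0$. A class $D\in O$ that is not big satisfies \eqref{eq:star}, since otherwise $(t+t')D$ would be big. So Corollary \ref{cor:hyperplanes}, with $\cP=\{\Delta\}$, gives finitely many classes $\gamma_j$.

Let $\R_{\geq0}\alpha$ be a $(K_X+\Delta+H)$-negative \emph{exposed} ray of $\cC$. This means that some class $D$ is non-negative on $\cC$ and $D^\perp\cap\cC=\R_{\geq0}\alpha$. Then $D\in\partial\Eff(X)$, and $D$ is positive on $\NE(X)_{K_X+\Delta\geq0}\setminus\{0\}$.

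As in \cite[Lemma 4.3]{Leh12}, $D-c(K_X+\Delta)$ is ample for some $c>0$. Indeed, otherwise we could separate this half-line from the ample cone. That would give a non-zero $\beta\in\NE(X)$ with $D\cdot\beta\leq0$ and $(K_X+\Delta)\cdot\beta\geq0$, which is impossible. We rescale $D$ so that $c=1$.

On a compact slice of $\NM(X)$, the class $D$ is non-negative and vanishes only at $\alpha$, where $K_X+\Delta+H$ is negative. So for $t'\gg0$ the class $t'D-(K_X+\Delta+H)$ is positive on the slice, that is, big. Thus $D\in O$, and $D\cdot\gamma_j=0$ for some $j$. Hence $\R_{\geq0}\alpha=\R_{\geq0}\gamma_j$.

By Straszewicz's theorem \cite[Theorem 18.6]{Roc70}, every extremal ray of $\cC$ is a limit of exposed rays. So every $(K_X+\Delta+H)$-negative extremal ray is one of the finitely many exposed rays just found. This proves (2). Every coextremal ray is $(K_X+\Delta+H)$-negative for some ample $H$, so it is spanned by an integral class. Finally, $\cC$ is the sum of its extremal rays, and those that are not coextremal lie in $\NE(X)_{K_X+\Delta\geq0}$. This proves (1).
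\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:threefolds}]
Log resolutions exist by \cite{CP}. It remains to find a movable curve on a given coextremal ray $\R_{\geq0}\alpha$, and we argue as in \cite[Proposition 3.3]{Leh12}.

Take $D$ as in the previous proof. Near $D$, the boundary of $\Eff(X)$ coincides with the rational hyperplane $\alpha^\perp$. So we may move $D$ to a $\Q$-divisor with $D^\perp\cap\NM(X)=\R_{\geq0}\alpha$ and $D-(K_X+\Delta)$ ample. Perturb $\Delta$ to a rational boundary and apply Tanaka's Bertini theorem \cite[Theorem 1]{Tan17}. This gives $D\sim_\Q K_X+\Theta$ with $(X,\Theta)$ KLT and $\Theta$ big. On a log resolution $f:Y\to X$ we obtain a KLT $\Q$-pair $(Y,\Theta_Y)$ with $\Theta_Y$ big and $K_Y+\Theta_Y\sim_\Q f^*D+E$, where $E\geq0$ is exceptional.

In characteristic $p>3$, the minimal model program and the base point free theorem \cite[Theorems 1.2 and 1.3]{HW} give a log minimal model $Y\dashrightarrow Y'$ with $K_{Y'}+\Theta_{Y'}$ semi-ample. This divisor is not big, so it defines a fibration with positive dimensional fibres. A general complete intersection curve in a reduced general fibre avoids the locus, of codimension at least $2$, where $Y'\dashrightarrow Y$ is not a local isomorphism. It therefore lifts to a movable curve $C$ on $Y$ with $(f^*D+E)\cdot C=0$. Both terms are non-negative, so $D\cdot f_*C=0$. Hence the movable curve $f(C)$ spans $\R_{\geq0}\alpha$.
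\end{proof}

\section{Accumulation of coextremal rays for PLT pairs}
Here the characteristic is arbitrary. The example is a projective bundle of the same shape as \cite[Example 4.9]{Leh12}, over a different base.

\begin{proof}[Proof of Theorem \ref{thm:plt}]
Let $W$ be the blow-up of $\PP^2$ at the nine base points of a general pencil of cubics. Then $|-K_W|$ is an elliptic fibration with irreducible fibres and Mordell--Weil rank $8$. Let $\ell_0$ be the class of the lines through one base point. Let $\ell_i$ be its images under the powers of the translation by a non-torsion section. Each $\ell_i$ is base point free, with $\ell_i^2=0$ and $K_W\cdot\ell_i=-2$. By Nakai's criterion $\ell_i-K_W$ is ample.

The translation has infinite order on $N^1(W)$, since it carries a section to infinitely many distinct $(-1)$-curves. An isometry of the N\'eron--Severi lattice that fixes an ample class has finite order. So the $\ell_i$ are distinct.

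Let $N$ be very ample on $W$, and let $g:X=\PP(\cO_W\oplus\cO_W(N))\to W$. There are disjoint sections $S$ and $T\sim S+g^*N$, with $|T|$ base point free, and $K_X+S\sim g^*K_W-T$. The class $C_i=T\cdot g^*\ell_i$ lies in $\NM(X)$. For small $\ve>0$, depending on $i$, put $D_i=\ve S+g^*\ell_i$. Then
\[D_i-(K_X+S)\equiv(1+\ve)T+g^*(\ell_i-K_W-\ve N)\]
is ample, so $D_i$ is positive on $\NE(X)_{K_X+S\geq0}\setminus\{0\}$. Also $D_i$ is effective and $D_i\cdot C_i=0$.

If $\alpha\in\NM(X)$ and $D_i\cdot\alpha=0$, then $S\cdot\alpha=0$ and $\ell_i\cdot g_*\alpha=0$. By the Hodge index theorem, the nef class $g_*\alpha$ is a multiple of $\ell_i$. Hence $\alpha$ is a multiple of $C_i$. So the $C_i$ span distinct coextremal rays of $(X,S)$. For the ample divisor $H=\frac12(T+g^*N)$ we have
\[(K_X+S+H)\cdot C_i=-2-N\cdot\ell_i+N\cdot\ell_i=-2\qquad\text{for all }i.\]
In particular these rays accumulate at a $(K_X+S)$-negative ray.
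\end{proof}

\end{document}
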